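\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\HH{\mathbb{H}}
\def\Cr{\mathcal{C}}
\def\X{\mathcal{X}}
\def\im{\operatorname{Im}}
\def\k{\kappa}
\def\l{\lambda}
\def\ga{\gamma}
\def\ve{\varepsilon}
\def\vp{\varphi}
\def\tu{\tilde{u}}
\def\tv{\tilde{v}}
\def\hf{\hat{f}}
\title{\bf Lyapunov Rigidity of Painlev\'e VI}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
The Lyapunov exponent of Painlev\'e VI is compared with its entropy.
For all parameters and all non-elementary loops, the positive exponent of the
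Poincar\'e return map, with respect to its measure of maximal entropy, is shown to be
at least the entropy. Equality holds precisely for the parameters of Picard.
The proof rests on the tangencies between two foliations of the phase space,
the Schwarz lemma, and the boundary behavior of holomorphic functions.
\end{abstract}

\section{Introduction} \label{sec:intro}

The global dynamics of the sixth Painlev\'e equation is chaotic, and its entropy does
not depend on the parameters. The entropy therefore cannot distinguish the equation
which Picard solved by elliptic functions from the other members of the family.
We shall show that the Lyapunov exponent can.

The equation is the Hamiltonian system $dq/dz=\partial H/\partial p$,
$dp/dz=-\partial H/\partial q$ over $Z=\mathbb{P}^1-\{0,1,\infty\}$, where
\begin{align*}
z(z-1)H={}&q(q-1)(q-z)p^2+\k_0(\k_0+\k_4)(q-z)\\
&-\{\k_1(q-1)(q-z)+(\k_2-1)q(q-1)+\k_3q(q-z)\}p
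\end{align*}
and $\k$ ranges over
$\mathcal{K}=\{\k\in\C^5 : 2\k_0+\k_1+\k_2+\k_3+\k_4=1\}$.
Its solution germs at $z$ form a smooth complex surface $M_z(\k)$.
Continuation along a loop $\ga\in\pi_1(Z,z)$ defines an automorphism $\ga_*$ of
$M_z(\k)$, the Poincar\'e return map.

\begin{definition}
A loop is {\sl elementary} if it is conjugate to a power of a simple loop around one
of the points $0$, $1$, $\infty$, and {\sl non-elementary} if it is not.
\end{definition}

Iwasaki and Uehara \cite{IU1} attached to each non-elementary loop an explicitly
computable quadratic unit $\l(\ga)\ge 3+2\sqrt2$. For generic $\k$ they proved that
$\ga_*$ is chaotic: it has a mixing invariant probability measure $\mu_\ga$ of entropy
$h(\ga)=\log\l(\ga)$, with Lyapunov exponents $L_-(\ga)<0<L_+(\ga)$, whose support is
approximated by saddle periodic points. The genericity assumption was removed in
\cite{CL,Cantat,IU2}, and $\mu_\ga$ is the unique measure of maximal entropy.

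The strength of the hyperbolicity is less well understood. The estimate in \cite{IU1},
which comes from \cite{BD}, is $L_+(\ga)\ge\frac18\log\l(\ga)$.
Dujardin's theorem \cite{Dujardin} gives the constant $\frac12$, which is optimal among
birational surface maps. For complex H\'enon maps, Bedford and Smillie proved that the
exponent is at least the entropy, and they characterized equality by a connectivity
property \cite{BS3,BS5,BS6}. Cantat's dictionary \cite{Cantat} between H\'enon maps and
Painlev\'e VI leads one to expect the same inequality here, but it does not say for
which parameters equality occurs. Strict inequality is known in real, uniformly
hyperbolic situations, such as the Fibonacci trace map at positive coupling \cite{DGY}.
We settle the question for every loop and every complex parameter. The answer resembles
the Kummer rigidity theorem of Cantat and Dupont \cite{CD} for compact surfaces.

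\section{Main Results} \label{sec:result}

\begin{definition} \label{def:picard}
We call $\k\in\mathcal{K}$ a {\sl Picard parameter} if either
$\k_1,\dots,\k_4$ are integers with even sum, or they all belong to $\frac12+\Z$.
\end{definition}

Picard's equation itself is the case $\k_1=\k_2=\k_3=\k_4=0$; see \cite{Mazzocco}.
Our main theorem gives the optimal form of the hyperbolicity in the chaos theorem of
\cite{IU1}.

\begin{theorem} \label{thm:main}
For every $\k\in\mathcal{K}$ and every non-elementary loop $\ga$, the Lyapunov
exponents of $\ga_*$ with respect to $\mu_\ga$ satisfy
\[
L_+(\ga)=-L_-(\ga)\ \ge\ \log\l(\ga)=h(\ga).
\]
Equality holds if and only if $\k$ is a Picard parameter.
\end{theorem}

\begin{corollary} \label{cor:dim}
The Hausdorff dimension of $\mu_\ga$ is $2$ if $\k$ is a Picard parameter, and is
strictly less than $2$ otherwise.
\end{corollary}

\begin{example}
An eight-loop has $\l(\ga)=3+2\sqrt2$ and a Pochhammer loop has $\l(\ga)=9+4\sqrt5$
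\cite{IU1}. The minimum of $L_+(\ga)$ over $\mathcal{K}$ is thus $\log(3+2\sqrt2)$ in
the first case and $\log(9+4\sqrt5)$ in the second, and both minima are attained
exactly at the Picard parameters.
\end{example}

\begin{remark}
Picard parameters lie on the walls excluded in \cite{IU1}, so the inequality is strict
for all the parameters treated there. Our proof of strictness is by contradiction.
It gives no numerical lower bound for $L_+(\ga)-h(\ga)$, and we do not prove that this
difference is bounded away from zero uniformly in $\ga$.
\end{remark}

\begin{remark}
Two ideas are borrowed from Bedford and Smillie: the study of the tangencies between the
forward and backward escape foliations \cite{BS5}, and the lamination by graphs which
appears when the exponent is minimal \cite{BS6}. We prove what we need of both in the
present setting. The main new step is to show that minimality excludes all tangencies.
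\end{remark}

The argument is arranged as follows. Coordinates on the escaping sets are recalled in
\S\ref{sec:coord}, and the inequality is proved in \S\ref{sec:bound}.
In \S\ref{sec:cayley} we show that only the Cayley cubic has no tangencies.
Assuming equality, we show in \S\ref{sec:graphs} that the two escape coordinates are
related by a M\"obius transformation along any curve of tangencies.
This curve is followed to its boundary in \S\ref{sec:boundary}, and a contradiction is
reached in \S\ref{sec:none}. The main results are deduced in \S\ref{sec:back}.

\section{Coordinates on the Escaping Sets} \label{sec:coord}

Fix $\k$ and a non-elementary loop $\ga$. Write $M=M_z(\k)$, $f=\ga_*$, $\l=\l(\ga)$,
$\mu=\mu_\ga$ and $\chi=L_+(\ga)$, and fix a K\"ahler metric on $M$.
The Riemann--Hilbert correspondence \cite{IIS,IU2} makes $M$ the minimal resolution of
the normal affine cubic surface
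\[
S:\quad x_1x_2x_3+x_1^2+x_2^2+x_3^2-\theta_1x_1-\theta_2x_2-\theta_3x_3+\theta_4=0 .
\]
Here, with $a_i=2\cos\pi\k_i$ for $\{i,j,k\}=\{1,2,3\}$ and $a_4=-2\cos\pi\k_4$,
\begin{equation} \label{eq:theta}
\theta_i=a_ia_4+a_ja_k,\qquad
\theta_4=a_1a_2a_3a_4+a_1^2+a_2^2+a_3^2+a_4^2-4 .
\end{equation}
The map $f$ descends to a polynomial automorphism of $S$. It preserves a nowhere
vanishing holomorphic $2$-form $\omega$ on $M$, so that $L_-(\ga)=-\chi$.

We may replace $\ga$ by a conjugate or by a power. After doing so, the following facts
are available from \cite[\S3]{Cantat} (see also \cite{Girand,Abboud}).
We write $\HH$ for the upper half-plane and $d^c=i(\bar\partial-\partial)$.

\begin{theorem} \label{thm:known}
Let $U^+$ and $U^-$ be the sets of points with unbounded forward orbit and unbounded
backward orbit respectively.
\begin{enumerate}
\item There are lattices $\Lambda,\tilde\Lambda\subset\R^2$ and biholomorphisms
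$U^+\cong(\HH\times\C)/\Lambda$, $U^-\cong(\HH\times\C)/\tilde\Lambda$, with coordinates
$(u,v)$ and $(\tu,\tv)$, such that
\[
f(u,v)=(\l u,\l^{-1}v),\qquad f^{-1}(\tu,\tv)=(\l\tu,\l^{-1}\tv).
\]
\item The functions $G^+=\im u$ and $G^-=\im\tu$, extended by zero outside $U^+$ and
$U^-$, are continuous and plurisubharmonic on $M$, and $\max(G^+,G^-)$ is proper.
\item After a rescaling of the coordinates, $\mu=dd^cG^+\wedge dd^cG^-$.
\end{enumerate}
\end{theorem}

Assertion (1) is the monomial normal form of $f^{\pm1}$ at infinity, written in
logarithmic eigencoordinates. Each statement below has a mirror image for $f^{-1}$,
whose objects carry a tilde. A {\sl vertical line} is a set $\{u=\mathrm{const}\}$ in
$\HH\times\C$.

Since $\Lambda$ is invariant under $\mathrm{diag}(\l,\l^{-1})$, neither $\Lambda$ nor
its dual has a nonzero vector on a coordinate axis. Fourier series will be indexed by
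the vectors $k=(\alpha,\beta)$ of the dual lattice. We use Koecher's principle in the
following form.
\begin{quote}
(K) Let $\sum d_ke^{i(\alpha u+\beta v)}$ converge absolutely at a point with
$\im u>0$ and $\pm\im v>0$. Suppose that replacing $k$ by $(\l\alpha,\l^{-1}\beta)$
multiplies $d_k$ by a fixed nonzero constant. Then $d_k=0$ unless $k=0$, or $\alpha>0$
and $\pm\beta>0$.
\end{quote}
Indeed, along the orbit of any other $k$ the terms would grow doubly exponentially.
By (K) with both signs, the invariant function $\omega/(du\wedge dv)$ is constant.
We normalize $\omega=du\wedge dv$; likewise $\omega$ is a constant multiple of
$d\tu\wedge d\tv$. On $U^+\cap U^-$ we put
\[
h=\frac{du\wedge d\tu}{\omega}=\frac{\partial\tu}{\partial v},\qquad \Cr=\{h=0\}.
\]
Then $h\circ f=h$, and $\Cr$ is the locus of tangencies between the foliations $du=0$
and $d\tu=0$.

\begin{lemma} \label{lem:sector}
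Let $\Omega_\pm=\{\pm\im u\cdot\im v>C_0\}$ with $C_0$ large.
\begin{enumerate}
\item On $U^+$, each of $G^+G^-$ and $\im u\cdot|\im v|$ is bounded wherever the other
is bounded. In particular $G^->0$ on $\Omega_\pm$.
\item There are real constants $c_\pm$, $c'_\pm$ with $\pm c_\pm>0$ such that on
$\Omega_\pm$
\[
\tu=c_\pm v+c'_\pm+\sum_{\alpha>0,\ \pm\beta>0}d_ke^{i(\alpha u+\beta v)} .
\]
Moreover $h\to c_\pm$ uniformly as $\pm\im u\cdot\im v\to\infty$.
Thus $G^+G^-$ is bounded on $\Cr$.
\item On a vertical line, each component of $\{G^->0\}$ meets $\Omega_+\cup\Omega_-$,
and the zeros of $h$ are isolated.
\end{enumerate}
\end{lemma}

\begin{proof}
The two functions in (1) are $f$-invariant and proper on $\{1\le G^+\le\l\}$, which
proves (1). On the convex tube $\Omega_\pm$ the function $G^-$ is pluriharmonic and
periodic. Its mean over $\R^2/\Lambda$ is therefore affine in $(\im u,\im v)$, and
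$G^-\circ f=\l^{-1}G^-$ makes it equal to $c_\pm\im v$. The other Fourier terms obey (K).
Since $G^-\to+\infty$ as $\im v\to\pm\infty$, we have $\pm c_\pm>0$. To find the limit of
$h$ we may assume by invariance that $1\le\im u/|\im v|\le\l^2$, and then dominated
convergence applies. This proves (2).

Finally, the restriction of $G^-$ to a component as in (3), extended by zero, is a
nonconstant subharmonic function on $\C$. It is unbounded, so (3) follows from (1)
and (2).
\end{proof}

\section{Tangencies and the Lower Bound} \label{sec:bound}

Let $q\ge0$ be a smooth function supported in $[1,2]$ with integral $1$.
Let $Q''=q$ with $Q=0$ near $0$, and put $Q_n(x)=\l^{-n}Q(\l^nx)$. Set
\begin{gather*}
dV=dG^+\wedge d^cG^+\wedge dG^-\wedge d^cG^-\qquad\text{on }U^+\cap U^-,\\
m_{j,k}=dd^cQ_j(G^+)\wedge dd^cQ_k(G^-)=\l^{j+k}q(\l^jG^+)\,q(\l^kG^-)\,dV .
\end{gather*}
Then $f_*m_{j,k}=m_{j-1,k+1}$. Since $Q_n(x)\to x$ uniformly on $[0,\infty)$, we have
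$m_{j,k}\to\mu$ as $j,k\to\infty$. The map $G=(G^+,G^-):U^+\cap U^-\to(0,\infty)^2$ is
proper. We average $\log|h|$ over its fibers, in the manner of a Ronkin function.

\begin{lemma} \label{lem:convex}
We have $G_*(dV)=ds\,dt$ and $G_*(\log|h|\,dV)=N(s,t)\,ds\,dt$, where $N$ is convex,
nonincreasing in each variable, and satisfies $N(\l s,\l^{-1}t)=N(s,t)$. Moreover
\begin{equation} \label{eq:Nss}
\partial_s^2N=G_*\bigl(dd^c\log|h|\wedge dG^-\wedge d^cG^-\bigr).
\end{equation}
\end{lemma}

\begin{proof}
For a test function $\phi(s,t)$ and $\ell=aG^++bG^-$, pluriharmonicity gives
\[
dd^c(\phi\circ G)\wedge d\ell\wedge d^c\ell
=\bigl((b\,\partial_s-a\,\partial_t)^2\phi\bigr)\circ G\ dV .
\]
Integrate this identity against $1$. We see that the density of $G_*(dV)$ is affine.
It is invariant under $(s,t)\mapsto(\l s,\l^{-1}t)$, hence constant, and the constant is
$1$ because $m_{j,k}\to\mu$. Integrating against the plurisubharmonic function $\log|h|$
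gives the convexity of $N$ and \eqref{eq:Nss}. The invariance of $N$ follows from that of
$h$. By Lemma \ref{lem:sector}, $N$ is bounded above for large $st$, so convexity forces
it to be nonincreasing.
\end{proof}

\begin{lemma} \label{lem:bound}
The convex nonincreasing function $N_0(s)=\int N(s,t)q(t)\,dt$ satisfies
\[
N_0(1)\le N_0(\l^{-n})\le n(\chi-\log\l)+o(n)\qquad(n\to\infty).
\]
In particular $\chi\ge\log\l$.
\end{lemma}

\begin{proof}
On the support of $m_{n,0}$ the form $d\tu$ is bounded. The identity
$du=\l^{-n}(f^n)^*du$ gives $\|du\|\le C\l^{-n}\|Df^n\|$ there. Hence
\[
N_0(\l^{1-n})\le\int\log|h|\,dm_{n,0}\le C-n\log\l+\int\log\|Df^n\|\,dm_{n,0}.
\]
Fix $r$ and cut the orbit into blocks of length $r$. The last integral is at most
\[
\sum_{0\le j<n/r}\int\log\|Df^r\|\,dm_{n-jr,\,jr}+O(1)
=\frac nr\int\log\|Df^r\|\,d\mu+o(n).
\]
As $r\to\infty$, the quantity $r^{-1}\int\log\|Df^r\|\,d\mu$ tends to $\chi$.
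\end{proof}

\section{The Cayley Cubic} \label{sec:cayley}

\begin{theorem} \label{thm:flat}
If $\Cr$ is empty, then $S$ has four singular points.
\end{theorem}

\begin{proof}
We first show, by an area theorem, that $\tu$ is an affine function of $v$.
On $\Omega_\pm$ put $\zeta=(\tu-c'_\pm)/c_\pm$, and solve for $v=\Xi_\pm(u,\zeta)$ when
$\pm\im\zeta$ is large. The flow of $-ih^{-1}\partial/\partial v$ preserves $u$ and
decreases $G^-$ at unit speed. By properness it exists for all negative times, and for
positive times as long as $G^->0$. It extends $\Xi_\pm$ to $\{\pm\im\zeta>0\}$, and the
two maps $(u,\zeta)\mapsto(u,\Xi_\pm)$ are injective with disjoint images. We can write
\[
\Xi_\pm=\zeta+\sum_{\pm\beta>0}e_k\,e^{i(\alpha u+\beta\zeta)} .
\]
Let $V(r)$ be the Euclidean volume of the part of $\{1<\im u<2\}/\Lambda$ which is not
covered by the images of $\{\pm\im\zeta>r\}$. If $A_0$ is the covolume of $\Lambda$, then
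$V(r)=2A_0r+o(1)$ as $r\to\infty$. Parseval's formula for $\partial\Xi_\pm/\partial\zeta$
gives
\[
V'(r)=2A_0+E(r),\qquad
E(r)=A_0\int_1^2\sum_k\beta^2|e_k|^2e^{-2(\alpha s+|\beta|r)}\,ds .
\]
Thus $0\le V(r)=2A_0r-\int_r^\infty E$. Letting $r\to0$, we find that all the $e_k$
vanish.

It follows that $U^+\cap U^-$ has the two components $\{\pm\im v>0\}$, on which
$\tu=c_\pm v+c'_\pm$. By the mirror statement, $u$ is a real affine function of $\tv$ on
each component, with slopes of opposite signs. So the two coordinate changes
$(u,v)\mapsto(\tu,\tv)$ are real affine maps $B_\pm$. They carry $\Lambda$ onto
$\tilde\Lambda$, because they induce isomorphisms on the quotients.
Hence $\iota=B_-^{-1}B_+$ is an automorphism of $T=\C^2/\Lambda\cong(\C^*)^2$, and its
linear part is diagonal with negative entries and determinant $1$.

Define a map $\Pi$ to $S$ by the chart of $U^+$ on $\{\im u>0\}$, and by the chart of
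$U^-$ composed with $B_\pm$ on $\{\pm\im v>0\}$. These definitions agree on overlaps.
Their union is a tube over a connected set whose convex hull is $\R^2$, so $\Pi$ extends
holomorphically to $T$ by Bochner's tube theorem. We have $\Pi\circ\iota=\Pi$ on
$\{\im v>0\}$, hence everywhere. If the linear part of $\iota$ were hyperbolic, the
Fourier coefficients of $\Pi$ would have constant modulus along infinite orbits, and
$\Pi$ would be constant. So this linear part is $-1$, and $\iota$ is an involution with
four fixed points.

The induced map $T/\iota\to S$ sends the complement of the compact set
$\{\im u=\im v=0\}/\iota$ bijectively onto $U^+\cup U^-$. It is proper, since
$\max(G^+,G^-)\circ\Pi$ is comparable to $\max(|\im u|,|\im v|)$. As $T/\iota$ is Stein,
the map is finite of degree one. It is an isomorphism because $S$ is normal.
\end{proof}

\section{Lamination by Graphs} \label{sec:graphs}

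From here to the end of \S\ref{sec:none} we assume that $\chi=\log\l$. This assumption
is symmetric in $f$ and $f^{-1}$. For $s>0$ put
\[
\nu_s=dd^c\max(G^+,s)\wedge dd^cG^- .
\]
These probability measures depend continuously on $s$, satisfy $f_*\nu_s=\nu_{\l s}$,
and tend to $\mu$ as $s\to0$.

\begin{lemma} \label{lem:graphs}
There is a family $\X$ of holomorphic functions $\vp:\HH\to\C$, closed under locally
uniform limits and invariant under $\Lambda$ and $f$, with the following properties.
\begin{enumerate}
\item The graphs $v=\vp(u)$ are pairwise disjoint, and their union $X$ is a closed subset
of $\{G^-=0\}$. In each vertical line, $X$ contains the boundary of the zero set of $G^-$.
\item Let $\tau_\zeta$ move points along these graphs from $u$ to $u+\zeta$. Then $\nu_s$
is carried by $X/\Lambda$, and $(\tau_\zeta)_*\nu_s=\nu_{s+\im\zeta}$.
\item If $w$ is the tangent vector to the graphs with $du(w)=1$, then
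$\int_0^1\!\int\|w\|^2d\nu_s\,ds$ is finite, the norm being that of $M$.
\end{enumerate}
\end{lemma}

\begin{proof}
The measures
\[
\varpi_n=\l^nq(\l^nG^-)\,dV=dG^+\wedge d^cG^+\wedge dd^cQ_n(G^-)
\]
converge weakly on $U^+$ to $\int\nu_s\,ds$. Call a point of $U^+\cap U^-$
{\sl $r$-regular} if it lies on a graph contained in a leaf of $d\tu=0$ and defined over
the hyperbolic disc of radius $r$ around its $u$-coordinate.

Hyperbolic discs are convex, $G^-$ is constant on leaves, and $G$ is proper. So a point
is $r$-regular unless some straight segment in that disc, lifted to the leaf from this
point, runs into $\Cr$. An irregular point is thus reached from a point $c\in\Cr$ by going
back along a lifted segment of some displacement $\zeta$. For generic $c$ there are
$m+1\le2m$ such lifts, where $m$ is the multiplicity of $\Cr$ at $c$. In the parameters
$(\zeta,c)$, the form $dV$ is the product of the area form of $\zeta$ with
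$dG^-\wedge d^cG^-|_{\Cr}$. Hence, for any $r$ and any compact interval
$I\subset(0,\infty)$, there are a compact interval $I'\subset(0,\infty)$ and a constant
$C$, independent of $n$, such that
\begin{align*}
\varpi_n\{\text{not $r$-regular},\ G^+\in I\}
&\le C\int_{\{G^+\in I'\}}dd^c\log|h|\wedge dd^cQ_n(G^-)\\
&=C\int_{I'}\frac{d^2}{ds^2}N_0(\l^{-n}s) .
\end{align*}
The last equality uses \eqref{eq:Nss} and the invariance of $N$.
By Lemma \ref{lem:bound}, the nonnegative increments $N_0(\l^{-n-1})-N_0(\l^{-n})$ have
Ces\`aro mean zero. Along a suitable sequence of $n$, the oscillation of the convex
function $N_0(\l^{-n}s)$ therefore tends to zero on every compact interval.
Along this sequence the right-hand side above tends to zero for all $r$ and $I$.

Let $\X$ consist of all locally uniform limits on $\HH$ of graphs which lie in leaves of
$d\tu=0$ with $G^-\to0$. Lemma \ref{lem:sector}(1) bounds the imaginary parts of such
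graphs on compact sets, so they form a normal family. Two limits are equal or disjoint by
Hurwitz's theorem. Consequently $X$ is closed, and the approximating graph through a point
near $X$ is close to the corresponding member of $\X$. By the estimate above, $X$ contains
the support of $\int\nu_s\,ds$. On a vertical line this measure is the Laplacian of $G^-$,
which varies continuously with the line and whose support is the boundary of the zero set.
This proves (1).

Moving regular points along their graphs by a fixed $\zeta$ is a translation in the
coordinates $(u,\tu)$, so it preserves $\varpi_n$. Passing to the limit gives (2).
Finally, let $w'$ be tangent to $d\tu=0$ with $du(w')=1$. Then $\|w'\|^2\varpi_n$ is a
constant multiple of the trace measure of $dd^cQ_n(G^-)$. Its mass on $\{G^+\le1\}$ is
bounded by the Chern--Levine--Nirenberg inequality, and (3) follows in the limit.
\end{proof}

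\begin{lemma} \label{lem:mobius}
If $\Cr\ne\emptyset$, there are a holomorphic function $\vp_*:\HH\to\C$ and a M\"obius
automorphism $A$ of $\HH$ with $A(\infty)\ne\infty$ such that the graph of $\vp_*$ lies in
$\Cr$. At the points of this graph, $\tu=A(u)$ and $d\tu=A'(u)\,du$ as covectors of $M$.
\end{lemma}

\begin{proof}
The family $\X$ is a holomorphic motion over $\HH$. By S{\l}odkowski's theorem \cite{Sl},
it extends to a partition of $\HH\times\C$ into holomorphic graphs which is topologically
trivial over $\HH$. On a vertical line, $G^-$ is harmonic off $X$. On a component of the
complement of $X$ it is therefore positive or identically zero, and by
Lemma \ref{lem:sector}(3) it is positive exactly when the component meets
$\Omega_+\cup\Omega_-$. Each $\Omega_\pm$ is connected and meets every vertical line.
Hence a graph of the partition which meets $U^-$ lies entirely in $U^-$.

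Let $c\in\Cr$, and write $d\tu=\varkappa\,du$ at $c$. Let $\vp_*$ be the graph of the
partition through $c$. Then $A(u)=\tu(u,\vp_*(u))$ is a holomorphic self-map of $\HH$ whose
derivative at $u(c)$ is $\varkappa$. The Schwarz--Pick lemma gives
$|\varkappa|\le G^-(c)/G^+(c)$. The mirror argument gives
$|\varkappa|^{-1}\le G^+(c)/G^-(c)$. So equality holds at every point of $\Cr$, and $A$ is
a M\"obius automorphism.

By the same equality, $\tu$ is a locally isometric function of $u$ on each branch of $\Cr$
at $c$. This function is M\"obius and has the same $1$-jet as $A$, so it equals $A$.
For $u$ near $u(c)$, the function $v\mapsto\tu(u,v)-A(u)$ has some number $r\ge2$ of zeros
near $v(c)$, counted with multiplicity. Its derivative has $r-1$ zeros there, and we have
just seen that all of them are zeros of the function. Hence there is a single zero, of
multiplicity $r$, and it must be $\vp_*(u)$. So the graph lies in $\Cr$ near $c$, and
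therefore everywhere. Finally $A$ is not affine, because $G^+G^-$ is bounded on $\Cr$.
\end{proof}

\section{Boundary Behavior of the Graphs} \label{sec:boundary}

Let $Y=(X\cap\{\im u=1\})/\Lambda$ and $\nu=\nu_1$. A point $p\in Y$ is represented by a
pair $(\vp,x)\in\X\times\R$, and we put
\[
F_p(u)=(x+u,\ \vp(x+u))\in M\qquad(u\in\HH).
\]
The measure $\nu$ is invariant under the flow $\tau_x$, $x\in\R$, and under the
homeomorphism $\hf=f\circ\tau_{i/\l-i}$ of $Y$. We have $F_{\hf p}(\l u)=f(F_p(u))$.

By Lemma \ref{lem:sector}(1), $|\im\vp(u)|\le C/\im u$, so $\vp'(u)=O((\im u)^{-2})$.
Thus $\vp$ has a real limit $b(\vp)$ as $\im u\to\infty$. A translation in $\Lambda$ which
preserves a graph preserves $b(\vp)$, so it lies on the first axis and is zero.
Hence $F_p$ is injective.

We use Pesin theory in its usual holomorphic form; see \cite{KM} and \cite[\S2]{BLS}.
For $\mu$-almost every $y$, the unstable and stable manifolds are the images of injective
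holomorphic immersions $E^u_y,E^s_y:\C\to M$ sending $0$ to $y$. We normalize them by
$\|(E^u_y)'(0)\|=1$ and $\omega((E^u_y)'(0),(E^s_y)'(0))=1$. Then
\[
f(E^u_y(\xi))=E^u_{f(y)}(a(y)\xi),\qquad f(E^s_y(\eta))=E^s_{f(y)}(\eta/a(y)),
\]
where $\log|a|$ is bounded and has integral $\chi$.

Given $\ve>0$, there is a small measurable function $\rho>0$ with
$e^{-\ve}\le\rho\circ f/\rho\le e^{\ve}$, and there are holomorphic charts $(\xi,\eta)$ of
radius $\rho(y)$ at $y$ whose axes are parametrized by $E^u_y$ and $E^s_y$. The charts and
their inverses have first and second derivatives bounded by $1/\rho$. Since the axes are
invariant and $f$ is linear on them, $f$ takes the form
\begin{equation} \label{eq:chart}
(\xi,\eta)\mapsto\Bigl(a\xi\,\bigl(1+O(|\eta|/\rho)\bigr),\
a^{-1}\eta\,\bigl(1+O(|\xi|/\rho)\bigr)\Bigr),
\end{equation}
and similarly for $f^{-1}$. In particular, if the backward orbit of a point stays in the
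charts and approaches that of $y$ at an exponential rate much larger than $\ve$, then the
point lies on the $\xi$-axis. We put $y_j=f^j(y)$, $\rho_j=\rho(y_j)$ and
$D_j=a(y_0)\cdots a(y_{j-1})$, so that $|D_j|=e^{j\chi+o(j)}$.

\begin{lemma} \label{lem:land}
For $\nu$-almost every $p$ the limit $y=e(p)=\lim_{s\to0}F_p(is)$ exists, and
$e_*\nu=\mu$. There is a univalent function $\psi_p:\HH\to\C$ such that
\[
F_p=E^u_y\circ\psi_p,\qquad \psi_{\hf p}(\l u)=a(y)\psi_p(u).
\]
After decreasing $\rho$ to a function on $Y$ with the same slow variation, we have in each
Stolz angle at $0$
\begin{equation} \label{eq:psi}
|\psi_p(u)|\le C\rho^{-2}(\im u)^{1/2}\qquad\text{whenever }\im u\le\rho^{10}.
\end{equation}
\end{lemma}

\begin{proof}
By Lemma \ref{lem:graphs}(3), the function $R(p)=(\int_0^1\|F_p'(is)\|^2ds)^{1/2}$ is in
$L^2(\nu)$. The curve $F_p(i(0,s])$ has length at most $R(p)s^{1/2}$ for $s\le1$, so
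$e(p)$ exists. Clearly $e\circ\hf=f\circ e$, and $e_*\nu=\lim\nu_s=\mu$.
Since $R(\hf^np)$ grows subexponentially, we may assume that $R\le1/\rho$.

For $s\le\rho^{10}$, the $k$-th backward image of $F_p(is)$ is within
$\rho^{-1}e^{\ve k}\l^{-k/2}s^{1/2}$ of $y_{-k}$. So this part of the ray lies on the
$\xi$-axis, where $F_p(i(0,s])$ has coordinate length at most $\rho^{-2}s^{1/2}$.

Next let $\Delta\Subset\HH$ be a disc containing $i$. By Lemma \ref{lem:graphs}(2),(3), the
area of $f^{-k}F_p(\Delta)=F_{\hf^{-k}p}(\l^{-k}\Delta)$ has mean $O(\l^{-k})$. Almost surely
it is less than $\l^{-k/2}$ for large $k$. We apply the area--diameter inequality
\cite{BrD}, as in \cite[\S3]{Dujardin}: on a smaller disc, the square of the diameter of
the image is at most a constant times this area. It follows that the backward image of any
compact part of $F_p(\HH)$ eventually lies on the $\xi$-axis. This defines $\psi_p$, which is
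univalent because $F_p$ is injective. Koebe's distortion theorem extends the estimate on the
ray to \eqref{eq:psi}.
\end{proof}

The next lemma is a version of the inclination lemma.

\begin{lemma} \label{lem:incl}
For $\nu$-almost every $p=(\vp,x)$, the entire curves
\[
\Psi_u(\eta)=\bigl(x+u,\ \vp(x+u)+\psi_p'(u)\eta\bigr)\in M
\]
converge to $E^s_{e(p)}(\eta)$, locally uniformly in $\eta\in\C$, as $u\to0$
nontangentially.
\end{lemma}

\begin{proof}
Fix a Stolz angle and a bound $|\eta|\le R$. Choose $\delta>0$ small in terms of $f$, and
then $\ve$ much smaller than $\delta$. Define $n$ by $1\le\l^n\im u<\l$, and put
$k=[\delta n]$ and $J=n-k$. With $y=e(p)$, let $(\xi_j(\tau),\eta_j(\tau))$ be the
coordinates of $f^j(x+u,\vp(x+u)+\tau)$ in the chart at $y_j$. By \eqref{eq:psi} applied to
$\hf^Jp$, for large $n$,
\[
\eta_J(0)=0,\qquad \xi_J(0)=D_J\psi_p(u),\qquad|\xi_J(0)|\le\l^{-k/3}.
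\]
At time $n$ our point is $(\l^n(x+u),\l^{-n}(\vp(x+u)+\tau))$, which stays in a fixed
compact subset of $U^+$ for $|\tau|\le\l^n$. Going back $k$ steps, we obtain a constant $B$,
depending only on $f$, such that $|D_J\psi_p'(u)|\le B^k\l^n$, and such that for
$|\tau|\le\l^{n/2}$ the first and second derivatives of $(\xi_J,\eta_J)$ are bounded by
$B^k\l^{-n}$ and $B^k\l^{-2n}$. In particular $|\psi_p'(u)|\le\l^{n/4}$.

Now $\omega=du\wedge dv$ is invariant and equals $(1+o(1))\,d\xi\wedge d\eta$ at the point
$(\xi_J(0),0)$. Therefore $D_J\psi_p'(u)\,\eta_J'(0)=1+o(1)$. For $\tau=\psi_p'(u)\eta$,
Taylor's formula then gives
\[
|\xi_J|\le2\l^{-k/3},\qquad\eta_J=(1+o(1))\,\eta/D_J .
\]
Choose $j_0$ such that $\sum_{j\ge j_0}R/(|D_j|\rho_j)$ is small. By \eqref{eq:chart} and
descending induction, for $j_0\le j\le J$ the point stays in the charts and
\[
|\xi_j|\le4\l^{-k/3}|D_j/D_J|,\qquad\eta_j=(1+o(1))\,\eta/D_j .
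\]
Indeed, the relative error in $\xi_j$ is controlled by $\sum|\eta_i|/\rho_i$, which is small
by the choice of $j_0$. The relative error in $\eta_j$ is controlled by
$\sum|\xi_i|/\rho_i\le\l^{-k/3}e^{O(\ve n)}$, which tends to zero.
So $f^{j_0}\Psi_u(\eta)$ tends to $E^s_{y_{j_0}}(\eta/D_{j_0})=f^{j_0}E^s_y(\eta)$.
\end{proof}

Call $\vp\in\X$ {\sl typical} if $(\vp,x)$ satisfies the last two lemmas for
Lebesgue-almost every $x$. By flow invariance and Fubini's theorem, $\nu$-almost every point
is represented by a typical graph. For such a graph, the functions $\psi_{(\vp,x)}(u-x)$
are affine coordinates on one and the same unstable manifold, so they differ by affine maps
of $\C$. We denote any one of them by $\psi_\vp(u)$.

\begin{lemma} \label{lem:plessner}
Let $\vp$ be typical. Let $\vp_1:\HH\to\C$ be holomorphic, and suppose that
$G^-(u,\vp_1(u))$ has nontangential limit $0$ almost everywhere on $\R$. Then for almost
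every $x$, as $u\to x$ nontangentially, $(u,\vp_1(u))$ converges to a point of the stable
manifold of $e(\vp,x)$. The vector $\psi_\vp'(u)\,\partial/\partial v$ at $(u,\vp_1(u))$
converges to a nonzero tangent vector of this manifold.
\end{lemma}

\begin{proof}
Put $\Theta=(\vp_1-\vp)/\psi_\vp'$. For almost every $x$, Lemma \ref{lem:incl} says that
$\eta\mapsto(u,\vp(u)+\psi_\vp'(u)\eta)$ converges to a parametrization $E$ of the stable
manifold of $y=e(\vp,x)$. The function $G^-\circ E$ is not identically zero. Otherwise $E$
would be bounded, so its projection to $S\subset\C^3$ would be constant, whereas $\mu$ gives
no mass to the exceptional curves. Thus $G^-\circ E$ is bounded below by a positive constant
on some disc. By hypothesis, $\Theta(u)$ omits this disc for $u$ close to $x$ in a Stolz
angle.

Plessner's theorem \cite[Chapter 6]{Pom} states that, at almost every boundary point, a
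holomorphic function either has a finite nontangential limit or maps every Stolz triangle
onto a dense set. So $\Theta$ has a finite limit $\eta_0$ at almost every $x$. The point and
the vector in the statement then converge to $E(\eta_0)$ and $E'(\eta_0)$.
\end{proof}

\section{Nonexistence of Tangencies} \label{sec:none}

We now consider the nonlinearity $n_p=\psi_p''/\psi_p'$. It satisfies
\begin{equation} \label{eq:n}
|n_p(u)|\le\frac3{\im u},\qquad n_{\tau_xp}(u)=n_p(u+x),\qquad
n_{\hf^kp}(u)=\l^{-k}n_p(\l^{-k}u),
\end{equation}
the first by Koebe's theorem. The map $\pi(\vp,x)=(x,b(\vp))$ from $Y$ to $\R^2/\Lambda$
intertwines $\hf$ with $\mathrm{diag}(\l,\l^{-1})$, and $\tau_x$ with the translation by
$(x,0)$. The latter flow is uniquely ergodic, so $\pi_*\nu$ is the Haar measure.

\begin{lemma} \label{lem:ap}
For $\nu$-almost every $p$ we have $n_p(u)=P(\pi(p);u)$, where
\[
P(x,b\,;u)=\sum_{\alpha>0}p_k\,e^{i\alpha u}e^{i(\alpha x+\beta b)} .
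\]
The series converges in $L^2(\R^2/\Lambda)$, also after taking the supremum of the remainder
over $u$ in a compact subset of $\HH$.
\end{lemma}

\begin{proof}
Let $\vp,\vp'$ be typical. Apply Lemma \ref{lem:plessner} to each of them, both times with
$\vp_1=\vp'$. It shows that $\psi_\vp'/\psi_{\vp'}'$ has a finite nonzero nontangential limit
almost everywhere. By Cauchy's estimate, its logarithmic derivative at $x+is$ is $o(1/s)$
for almost every $x$.

The relative product of $\nu$ with itself over $\pi$ is invariant under the diagonal actions
of $\hf$ and of the flow. By flow invariance and \eqref{eq:n}, the preceding observation
gives $n_{\hf^kp}(i)-n_{\hf^kp'}(i)\to0$ for almost every pair $(p,p')$. Invariance under
$\hf$ forces $n_p(i)=n_{p'}(i)$ almost surely, and flow invariance then gives $n_p=n_{p'}$.
So $n_p$ depends only on $\pi(p)$.

By the second relation in \eqref{eq:n}, the $k$-th Fourier coefficient is a multiple of
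$e^{i\alpha u}$. By the first, it vanishes unless $\alpha>0$. The uniformity in $u$ follows
from the mean value inequality.
\end{proof}

Thus the nonlinearity oscillates with frequencies that are linear in $u$, and its mirror
image with frequencies that are linear in $\tu$. A curve of tangencies forces the two to
agree through a non-affine change of variable.

\begin{lemma} \label{lem:affine}
If $\Cr\ne\emptyset$, then $\psi_p$ is linear for $\nu$-almost every $p$.
\end{lemma}

\begin{proof}
Take $\vp_*$ and $A$ from Lemma \ref{lem:mobius}. This curve is also a graph over
$\tu\in\HH$, and both $G^+$ and $G^-$ tend to zero at almost every point of its boundary.
So Lemma \ref{lem:plessner} and its mirror image apply to it, for any typical $\vp$ and
$\tilde\vp$. The fields $\partial/\partial v$ and $\partial/\partial\tv$ are
$\omega$-dual to $du$ and $d\tu$ up to constants. Along the curve,
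$\partial/\partial\tv$ is therefore a constant times $A'(u)\,\partial/\partial v$.
It follows that
\[
\psi_\vp'(u)\big/\tilde\psi_{\tilde\vp}'(A(u))
\]
has a finite nonzero nontangential limit at almost every $x$.

Take its logarithmic derivative at $u=x+i\l^{-n}$, multiply by $\l^{-n}$, and note that
$A(u)=A(x)+\l^{-n}(iA'(x)+o(1))$. By Lemma \ref{lem:ap} and \eqref{eq:n} we obtain
\begin{equation} \label{eq:match}
P(\l^nx,\l^{-n}b\,;i)-A'(x)\,\tilde P(\l^nA(x),\l^{-n}\tilde b\,;iA'(x))\longrightarrow0
\end{equation}
for almost every $(x,b,\tilde b)\in\R^3$.

Fix $k=(\alpha,\beta)$ and a compact interval $I$ avoiding the pole of $A$. Multiply
\eqref{eq:match} by $e^{-i\alpha\l^nx}$ and integrate over $I\times[0,1]^2$. The result tends
to zero by bounded convergence. The images of Lebesgue measure under
\[
(x,b)\mapsto(\l^nx,\l^{-n}b),\qquad(x,\tilde b)\mapsto(\l^nA(x),\l^{-n}\tilde b)
\]
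have densities on the two tori which are bounded independently of $n$. By
Lemma \ref{lem:ap} we may therefore compute the limit term by term. The first series
contributes $|I|\,p_ke^{-\alpha}$. Each term of the second contributes a bounded multiple of
\[
\int_IA'(x)\,e^{-\tilde\alpha A'(x)}\,e^{i\l^n(\tilde\alpha A(x)-\alpha x)}\,dx,
\qquad\tilde\alpha>0 .
\]
Since $A$ is not affine, the phase has at most two stationary points, and this integral
tends to zero. Hence every $p_k$ vanishes and $\psi_p$ is affine. It is linear by
\eqref{eq:psi}.
\end{proof}

\begin{lemma} \label{lem:heins}
If $\Cr\ne\emptyset$, then for $\mu$-almost every $y$ there are a nonzero real linear form
$\ell$ on $\C$ and a constant $c\ge0$ such that $G^+\circ E^u_y=\max(\ell,-c\ell)$.
\end{lemma}

\begin{proof}
Extend the linear function $\psi_p$ to $\C$ and put
$g_p=G^+\circ E^u_{e(p)}\circ\psi_p$. This is a continuous nonnegative subharmonic function,
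equal to $\im u$ on the closed upper half-plane, and $g_{\hf p}(\l u)=\l g_p(u)$.
Consider the classical Phragm\'en--Lindel\"of mean
\[
I_p(r)=\frac1r\int_\pi^{2\pi}g_p(re^{i\vartheta})\,|\sin\vartheta|\,d\vartheta .
\]
For a harmonic function vanishing on the diameter of a half-disc, this mean does not depend
on $r$. Comparing $g_p$ with its harmonic majorant in a lower half-disc, we see that $I_p$ is
nondecreasing, and that it is constant only if $g_p$ is harmonic in the lower half-plane.

Now $I_{\hf p}(r)=I_p(r/\l)\le I_p(r)$, and $\hf$ preserves $\nu$. So equality holds almost
surely for all $r\in\l^{\Z}$, and $I_p$ is constant. In the lower half-plane $g_p$ is thus a
nonnegative harmonic function with zero boundary values, that is, a multiple of $|\im u|$.
Since $e_*\nu=\mu$, the lemma follows.
\end{proof}

\begin{theorem} \label{thm:none}
If $\chi=\log\l$, then $\Cr$ is empty.
\end{theorem}

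\begin{proof}
Suppose not, and follow the graph of $\vp_*$ to a boundary point $x$ outside a null set.
By Lemma \ref{lem:plessner} and its mirror image, the limit point lies on the stable manifold
of $y=e(\vp,x)$ and on the unstable manifold of $\tilde y=\tilde e(\tilde\vp,A(x))$.
The two manifolds are tangent there, because $\partial/\partial v$ and
$\partial/\partial\tv$ are parallel along $\Cr$. Both $e$ and $\tilde e$ have distribution
$\mu$, so we may assume that $y$ and $\tilde y$ lie in any prescribed set of full measure.

Let $\Gamma(\tau)=E^u_{\tilde y}(\xi_*+\tau)$, where $\Gamma(0)$ is the point of tangency.
By Lemma \ref{lem:heins}, $G^+\circ\Gamma$ is a convex function on $\C$ which is not
identically zero. Let $(\xi_j(\tau),\eta_j(\tau))$ be the coordinates of $f^j\Gamma(\tau)$ in
the chart at $y_j$, for $j\ge j_0$ with $j_0$ large. Tangency means that
$\xi_{j_0}(\tau)=O(\tau^2)$.

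First suppose that $\xi_{j_0}\equiv0$. Then the open set $O\subset\C$ on which locally
$\Gamma=E^s_y\circ\sigma$, with $\sigma$ holomorphic, is nonempty. If $\sigma$ stayed bounded
along a sequence tending to a point of $\partial O$, the identity theorem would put that point
in $O$. So $\sigma\to\infty$ at $\partial O$. Rad\'o's theorem, applied to $1/\sigma$ extended
by zero, shows that the complement of $O$ is discrete. Then $G^+\circ\Gamma\equiv0$, which is
a contradiction.

Hence $\xi_{j_0}(\tau)$ vanishes at $0$ to a finite order $k\ge2$. By recurrence there is a
sequence of $n\to\infty$ along which
\begin{itemize}
\item $\rho_n$ is bounded below, and $|D_j/D_n|\le Ce^{-(n-j)\chi/2}$ for $0\le j\le n$;
\item $G^+\circ E^u_{y_n}$ converges to a function $g=\max(\ell,-c\ell)$ with $\ell\neq0$
and $c\ge0$.
\end{itemize}
Put $t_n=\delta|D_n|^{-1/k}$ with $\delta$ small, and let $|\tau|\le1$. By \eqref{eq:chart}
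and induction, the orbit of $\Gamma(t_n\tau)$ stays in the charts for $j_0\le j\le n$, with
\[
|\xi_j|\le C\delta^k|D_j/D_n|,\qquad|\eta_j|\le C/|D_j| .
\]
The factors $1+O(|\eta_j|/\rho_j)$ in \eqref{eq:chart} are summably close to $1$. By dominated
convergence their product tends to its nonzero value at $\tau=0$. After passing to a
subsequence, we thus have $(\xi_n,\eta_n)(t_n\tau)\to(C_1\tau^k,0)$ with $C_1\ne0$.
As $G^+$ is uniformly continuous on compact sets,
\[
\l^nG^+(\Gamma(t_n\tau))\longrightarrow g(C_1\tau^k)\qquad(|\tau|\le1).
\]
The limit is convex and nonnegative. It vanishes on $2k\ge4$ equally spaced radii, hence on
their convex hull, which is a neighborhood of $0$. But $g(C_1\tau^k)$ is homogeneous and not
identically zero. This contradiction proves the theorem.
\end{proof}

\section{Back to Painlev\'e VI} \label{sec:back}

It remains to express the conclusion in terms of $\k$. The only member of our family with
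four singular points is the Cayley cubic, $\theta=(0,0,0,-4)$
\cite[\S2]{Cantat}, \cite{CL}.

\begin{lemma} \label{lem:picard}
We have $\theta=(0,0,0,-4)$ if and only if $\k$ is a Picard parameter.
\end{lemma}

\begin{proof}
By \eqref{eq:theta}, the condition is that $a_ia_4=-a_ja_k$ for $\{i,j,k\}=\{1,2,3\}$ and
$a_1a_2a_3a_4+\sum a_i^2=0$. If one $a_i$ vanishes, the first three equations show that at
least three vanish, and the last shows that all do. This is the half-integer case.
Otherwise the first three equations say that the $a_i^2$ have a common value $a^2$ and that
$a_1a_2a_3a_4=-a^4$. The last then becomes $a^2=4$. This means that
$\k_1,\dots,\k_4$ are integers with even sum.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The inequality is Lemma \ref{lem:bound}. If equality holds, then $\Cr$ is empty by
Theorem \ref{thm:none}, so $S$ is the Cayley cubic by Theorem \ref{thm:flat}, and $\k$ is a
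Picard parameter by Lemma \ref{lem:picard}.

Conversely, the Cayley cubic is the quotient of $(\C^*)^2$ by inversion, and $f$ is induced by
a monomial map whose matrix has eigenvalues of moduli $\l^{\pm1}$ \cite[\S2]{Cantat}.
The image of the Haar measure of the compact torus has entropy $\log\l$, so it is $\mu$.
It gives no mass to the singular points, and its exponents are $\pm\log\l$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:dim}]
The map is holomorphic, so $\pm L_+(\ga)$ are its only exponents. By the Ledrappier--Young
formula \cite{LY}, the stable and unstable dimensions of $\mu_\ga$ are both
$h(\ga)/L_+(\ga)$. By \cite{BPS}, the dimension of $\mu_\ga$ is their sum
$2h(\ga)/L_+(\ga)$. The corollary now follows from Theorem \ref{thm:main}.
\end{proof}

\end{document}
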